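# The singularities of the Yamabe functional at its minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to every finite order, how the Yamabe functional can degenerate at a global minimizer. On a closed $n$-manifold that is not conformally round, a Yamabe minimizer has nullity at most $n$. This is the only restriction: every nonnegative analytic germ in $n$ variables occurs, up to a positive factor and to any prescribed order, as the reduced Yamabe functional at a unique minimizer. We deduce which sharp stability exponents occur in conformal classes with finitely many minimizers. The exponent is unbounded on every manifold that admits positive scalar curvature, which answers a question of Engelstein, Neumayer and Spolaor.

## 1. Introduction

Let $(M,g)$ be closed and connected, of dimension $n\ge3$. Put $p=\frac{2n}{n-2}$, $c_n=\frac{4(n-1)}{n-2}$, $L_g=-c_n\Delta+R_g$, and
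$$Q_g(u)=\frac{\int uL_gu}{\|u\|_p^2},\qquad Y=\inf Q_g .$$
Let $\mathcal M$ be the cone of positive minimizers. Engelstein, Neumayer and Spolaor [ENS] proved that, for some $\alpha$ and $c>0$,
$$Q_g(u)-Y\ge c\left(\frac{\operatorname{dist}_{H^1}(u,\mathcal M)}{\|u\|_{H^1}}\right)^{\alpha}\qquad\text{for all }u\ge0 .$$
We call the infimum of such $\alpha$ the *stability exponent* of $[g]$.

**Previous results.** The exponent is $2$ for the round sphere [BE] and for generic conformal classes [ENS]. On $S^1(1/\sqrt{n-2})\times S^{n-1}$ it is at least $4$ by [CCR, ENS], and Frank [F] showed that it equals $4$. To my knowledge no other value was known. Later work such as [AKRW] treats the exponent as an unspecified parameter, and [ENS] ask whether it can be arbitrarily large.

The exponent comes from the Łojasiewicz inequality for a finite-dimensional reduction of $Q_g$. The same reduction governs the convergence rate of the Yamabe flow [CCR]. The underlying question is therefore which reductions occur.

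**Reduced functions.** Let $v$ be a minimizer. Its *nullity* is the dimension of $\ker D^2Q_g(v)/\mathbb Rv$. If $Y\le0$, the nullity is zero. If $Y>0$, it is the multiplicity of the Laplace eigenvalue $R/(n-1)$ of the metric $v^{p-2}g$.

Choose linearly independent smooth functions $\theta_0,\dots,\theta_k$ with $\int v\theta_0=1$ and $\int v\theta_a=0$ for $a\ge1$. Require $D^2Q_g(v)$ to be positive definite on $\{w:\int w\theta_a=0\text{ for all }a\}$. Such a choice exists exactly when $k$ is at least the nullity. For small $\xi\in\mathbb R^k$, the restriction of $Q_g$ to
$$\Big\{u:\ \int u\theta_0=1,\ \int u\theta_a=\xi_a\ (1\le a\le k)\Big\}$$
has a unique critical point $u(\xi)$ near $v$. The analytic germ $q(\xi)=Q_g(u(\xi))\ge Y$ is a *reduced function* at $v$.

Any two reduced functions agree up to analytic changes of variables and adding squares of new variables. To see this, reduce using both sets of constraints and apply the Morse lemma with parameters.

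**Theorem A (sharp nullity bound).** A Yamabe minimizer in dimension $n$ has nullity at most $n$, unless it is a round sphere. Hence every non-round minimizer has a reduced function in $n$ variables.

**Theorem B (universality).** Let $M^n$ admit positive scalar curvature. Let $f\ge0$ be a real-analytic germ at $0\in\mathbb R^k$ with $f(0)=0$, and let $N\in\mathbb N$. Suppose that $k=n\ge4$, or that $n=3$ and $k=1$. Then $M$ carries a smooth metric that is the only unit-volume Yamabe minimizer in its conformal class and has a reduced function
$$q(\xi)=Y+cf(\xi)+O(|\xi|^{N+1}),\qquad c>0 .$$
If $k=n=3$, the same holds on the connected sum of $M$ with finitely many copies of $S^1\times S^2$.

Together, the two theorems classify the finite jets of reduced functions in every dimension, up to a positive factor. In particular, the bound in Theorem A is attained. If $f$ has finite Milnor number and $N$ is large, then $q-Y$ equals $cf$ in suitable analytic coordinates, by finite determinacy [T].

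For an analytic germ $f\ge0$ with an isolated zero, let $\ell(f)$ be the least $\alpha$ such that $f\ge c|\xi|^\alpha$ near $0$. This least value exists and is rational [BR]. Let $\mathcal L_n$ be the set of values of $\ell(f)$ for germs in $n$ variables.

**Corollary C.** The stability exponents of $n$-dimensional conformal classes with finitely many unit-volume minimizers are exactly the elements of $\mathcal L_n$. For $n\ge4$, all of them occur on every $M^n$ that admits positive scalar curvature. Moreover,
$$\bigcup_n\mathcal L_n=\{2,4\}\cup\big(\mathbb Q\cap[6,\infty)\big).$$

**Corollary D.** Let $M^n$, $n\ge3$, admit positive scalar curvature, and let $m\ge2$ be an integer. Then $M$ has a conformal class with a unique unit-volume minimizer and stability exponent exactly $2m$. Some Yamabe flow converges to this minimizer at the exact rate $t^{-1/(2m-2)}$.

The metrics we construct have small Yamabe constant. For germs with non-isolated zeros, we claim realization only to finite order.

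**Method and credit.** Theorem A adapts the test functions of Bakry and Ledoux [BL], whose diameter theorem was recently applied to Yamabe metrics in [ALLSW].

For Theorem B we start from the Sobolev inequality of order $(n-1)/n$ on $S^{n-1}$. It has the same exponent $p$ as the Yamabe problem and an $n$-parameter family of normalized extremals. Since it is nonlocal, it has enough perturbations to produce every jet. We transfer these perturbations to finite graphs and then to manifolds.

Passing from graphs to manifolds by a perturbation-stable argument is an idea of Colin de Verdière [CdV]. The gluing is related to work of Joyce [J] and Bär–Dahl [BD].

## 2. Proof of Theorem A

We may assume $Y>0$. Scale the minimizing metric $g$ so that $R=n(n-1)$, and integrate against the normalized volume. Minimality says
$$\|u\|_p^2\le\int u^2+\frac4{n(n-2)}\int|\nabla u|^2.\tag{1}$$
Let $\Delta\phi=-n\phi$ with $\phi\ne0$. We claim that
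$$(\max\phi)^2\le(n+1)\int\phi^2.\tag{2}$$

For $0\le\lambda<\lambda_*=1/\max\phi$, put $w=1-\lambda\phi$ and $I_j=\int w^{-j}$. Then $\lambda I_j'=j(I_{j+1}-I_j)$. Since $\Delta w=n(1-w)$, integration by parts gives
$$\int w^{-n}|\nabla w|^2=\frac n{n-1}(I_{n-1}-I_{n-2}).$$
Thus (1), applied to $u=w^{1-n/2}$, reads
$$I_n^{(n-2)/n}\le Z:=\frac{I_{n-2}+(n-2)I_{n-1}}{n-1}.$$
Also $\lambda Z'=(n-2)(I_n-Z)$. Hence $y=Z^{-2/(n-2)}$ satisfies $\lambda y'\ge-2(1-y)$. In other words, $(1-y)/\lambda^2$ is nonincreasing.

By Taylor expansion, its limit at $0$ is $(n+1)\int\phi^2$. The function $1-\lambda_*\phi$ vanishes at least quadratically at a maximum point of $\phi$. So $I_n\to\infty$ and $y\to0$ as $\lambda\uparrow\lambda_*$, and the limit at $\lambda_*$ is $(\max\phi)^2$. This proves (2).

If equality holds in (2), then each $w^{1-n/2}$ is extremal in (1). The scalar curvature of $w^{-2}g$ is then constant. It equals
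$$w^2R+2(n-1)w\Delta w-n(n-1)|\nabla w|^2=n(n-1)\big(1-\lambda^2(\phi^2+|\nabla\phi|^2)\big),$$
so $\phi^2+|\nabla\phi|^2$ is constant.

Let $\Phi=(\phi_1,\dots,\phi_\nu)$ be an orthogonal basis of the eigenspace, with $\int\phi_i^2=1/(n+1)$. Applying (2) to $e\cdot\Phi$ for unit vectors $e$ gives $|\Phi|\le1$. Integrating $|\Phi|^2$ gives $\nu\le n+1$.

Suppose $\nu=n+1$, so that $|\Phi|\equiv1$. Fix $x\in M$ and let $\phi=\Phi(x)\cdot\Phi$. This function has maximum $1$ at $x$ and gives equality in (2). Hence $\phi^2+|\nabla\phi|^2\equiv1$. Differentiating twice at $x$ shows that the eigenvalues of $\nabla^2\phi(x)$ are $0$ or $-1$. Their sum is $-n$, so $\nabla^2\phi(x)=-g$.

Differentiating $|\Phi|^2=1$ twice now gives $\sum d\phi_i\otimes d\phi_i=-\nabla^2\phi=g$ at $x$. Thus $\Phi:M\to S^n$ is a local isometry, hence a covering, hence an isometry. ∎

## 3. A uniform reduction

A *system* consists of a probability space $X$, a quadratic form $E(u)=D(u)+\int Vu^2$ with $V\ge0$, and mean-zero functions $\theta=(\theta_1,\dots,\theta_k)$, where $k\le n$. We allow two types:

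- $X$ is finite, with masses $m_i>0$, and $D(u)=\sum_{i<j}c_{ij}(u_i-u_j)^2$ with $c_{ij}\ge0$.
- $X$ is a closed manifold of unit volume, the data are smooth, and $D$ is a positive multiple of $\int|\nabla u|^2$.

Let $L$ be the operator of $E$. Put
$$Q(u)=\frac{E(u)}{(\int u^p)^{2/p}},\qquad\lambda(u)=\frac{E(u)}{\int u^p},\qquad\eta=\|V-1\|_n,$$
$$S_\xi=\Big\{u:\int u=1,\ \int u\theta=\xi\Big\},\qquad W=\Big\{w:\int w=0,\ \int w\theta=0\Big\}.$$
The system is *$\Lambda$-regular* if the following hold.

- **(R1)** $\|u\|_p^2\le\Lambda E(u)$ for all $u$.
- **(R2)** $(p-1)\|w\|_2^2\le(1-\Lambda^{-1})E(w)$ for $w\in W$.
- **(R3)** $|\theta|\le\Lambda$, and there are functions $e_a$ with $\int e_a=0$, $\int e_a\theta_b=\delta_{ab}$ and $E(e_a)\le\Lambda$.

We extend all forms complex-bilinearly. Write $\|u\|_E^2=E(u,\bar u)$ and $\|u\|_*=\|u\|_\infty+\|u\|_E$.

**Lemma 1.** There are $r_0,r,\eta_0,C>0$, depending only on $n$ and $\Lambda$, with the following properties for every $\Lambda$-regular system with $\eta\le\eta_0$.

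1. $\|L^{-1}F\|_*\le C\|F\|_n$.
2. For $\xi\in\mathbb C^k$ with $|\xi|<r$, the function $Q|_{S_\xi}$ has exactly one critical point $u(\xi)$ with $\|u(\xi)-1\|_*\le r_0$. The function $q(\xi)=Q(u(\xi))$ is holomorphic, is bounded by $C$, and varies continuously in continuous families of systems. For real $\xi$, the point $u(\xi)$ is real and $D^2Q(u(\xi))$ is positive definite on $W$.
3. If $|\xi|<r$, $v\in S_\xi$ and $\|v-1\|_*\le r_0$, then
$$|q(\xi)-Q(v)|\le C\sup\{|DQ(v)w|^2:\ w\in W,\ \|w\|_E\le1\}.$$

*Proof.* (1) The energy bound follows from (R1). For real $u=L^{-1}F$ and $h\ge0$ we have $E((u-h)_+)\le E(u,(u-h)_+)$. By (R1) and Hölder's inequality,
$$(h'-h)\,|\{u>h'\}|^{1/p}\le\Lambda\|F\|_n\,|\{u>h\}|^{1/2}\qquad(h'>h).$$
Since $p>2$, Stampacchia's iteration gives $u\le C\|F\|_n$. The same argument applies to $-u$.

(2) Suppose $E(u,w)=\int Fw$ for all $w\in W$. Then
$$Lu=F+c_0+c\cdot\theta,\qquad|c_0|+|c|\le C(\|u\|_E+\|F\|_2),\tag{3}$$
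where the bound comes from testing with $1$ and the $e_a$.

Define $TF\in W$ by $E(TF,w)=\int Fw$ for $w\in W$. Then $T1=0$, and part (1) together with (3) gives $\|TF\|_*\le C\|F\|_n$. Let $h_\xi$ be the element of $S_\xi$ that is $E$-orthogonal to $W$. Since $h_0=1-T(V-1)$, the same estimates give $\|h_\xi-1\|_*\le C(\eta+|\xi|)$.

The critical point equation on $S_\xi$ is
$$\Psi(u):=u-T\big(\lambda(u)u^{p-1}\big)=h_\xi .$$
The map $\Psi$ is holomorphic and uniformly bounded on a fixed $\|\cdot\|_*$-ball about $1$. It satisfies $\Psi(1)=1$ and $D\Psi(1)=I-(p-1)\lambda(1)T$, where $|\lambda(1)-1|\le\eta$.

By (R2), $D\Psi(1)$ is uniformly invertible on $L^2$ when $\eta$ is small. If $D\Psi(1)u=F$, then
$$\|u\|_*\le\|F\|_*+C\|u\|_n\le\|F\|_*+\tfrac12\|u\|_\infty+C\|u\|_2 .$$
As $T$ is compact, $D\Psi(1)$ is therefore uniformly invertible for $\|\cdot\|_*$ as well. The inverse function theorem, with Cauchy estimates for $\Psi$, gives $u(\xi)$ with uniform constants. It is the fixed point of a uniform contraction, so it depends continuously on the data.

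Direct differentiation gives, for $u$ near $1$,
$$|(D^2Q(u)-D^2Q(1))[w,w']|\le C\|u-1\|_*\|w\|_E\|w'\|_E .$$
On $W$ we have $D^2Q(1)[w,\bar w]=2\|w\|_E^2-2(p-1)\lambda(1)\|w\|_2^2$. So for small $r_0$ and $\eta_0$,
$$\operatorname{Re}D^2Q(u)[w,\bar w]\ge\Lambda^{-1}\|w\|_E^2\qquad(w\in W,\ \|u-1\|_*\le r_0).$$

(3) Let $w=v-u(\xi)\in W$. Integrating the Hessian along the segment from $u(\xi)$ to $v$ gives $\|w\|_E^2\le\Lambda|DQ(v)\bar w|$ and $|Q(v)-q(\xi)|\le C\|w\|_E^2$. ∎

## 4. Finite graphs with approximately prescribed jets

In this section $k=n$. Replace $N$ by a larger even integer, still called $N$. Let $P$ be the degree-$N$ Taylor polynomial of $f$, plus $|\xi|^N$. Then
$$P(\xi)\ge\tfrac12|\xi|^N\quad\text{near }0,\tag{4}$$
and it suffices to realize the $N$-jet $P$. Let $\mathcal P$ be the space of real polynomials of degree at most $N$ with no constant term, with a fixed norm.

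### 4.1 The model

Put $d=n-1$ and $s=d/n\in(0,1)$, so that $p=2d/(d-2s)$. Give $S^d\subset\mathbb R^n$ its uniform probability measure. Let $L_*$ act on spherical harmonics of degree $l$ by
$$\gamma_l=\prod_{i=0}^{l-1}\frac{i+d/2+s}{i+d/2-s}.$$
Thus $1=\gamma_0<\gamma_1=p-1<\gamma_2<\cdots$. We use two classical facts.

- The form of $L_*$ is $E_*(u)=\|u\|_2^2+\iint K(x,y)(u(x)-u(y))^2$, where $K=c|x-y|^{-d-2s}$ and $c>0$ [PS].
- $E_*(u)\ge\|u\|_p^2$, with equality exactly for the multiples of $v_z=(1-z\cdot x)^{-d/p}$, $|z|<1$ [L, Be].

The map $z\mapsto\xi=\int xv_z/\int v_z$ is a local analytic diffeomorphism at $0$. Write $U_\xi=v_z/\int v_z$. By analytic continuation, for small complex $\xi$,
$$E_*(U_\xi)=\Big(\int U_\xi^p\Big)^{2/p},\qquad L_*U_\xi=\frac{E_*(U_\xi)}{\int U_\xi^p}\,U_\xi^{p-1}.\tag{5}$$

Take nested finite partitions of $S^d$ whose level-$j$ cells have diameter at most $C2^{-j}$ and measure at least $c2^{-jd}$. For instance, project radially the dyadic subdivisions of the faces of a cube. Let $\Pi_j$ be averaging over the level-$j$ cells. Fix $\tau\in(s,1)$ and set
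$$H(u)=\sum_{j\ge0}4^{\tau j}\|u-\Pi_ju\|_2^2 .$$
This form is bounded on Lipschitz functions and lower semicontinuous on $L^2$. Also
$$\|(\Pi_{j+1}-\Pi_j)u\|_p\le C2^{(s-\tau)j}H(u)^{1/2}.$$
Hence sets on which $H(u)+\|u\|_2^2$ is bounded are precompact in $L^p$.

Call a form *elementary* if it equals $c\|u\|_2^2+\iint A(x,y)u(x)u(y)$ for a real constant $c$ and a real symmetric polynomial kernel $A$.

**Lemma 2.** There are elementary forms $B_t$, affine in $t\in\mathcal P$, such that
$$b_t(\xi):=\frac{(H+B_t)(U_\xi)}{(\int U_\xi^p)^{2/p}}=P(\xi)+t(\xi)+O(|\xi|^{N+1}),$$
and $(H+B_0)(v_z)>0$ whenever $0<|z|<1$.

*Proof.* Let $h$ be a homogeneous harmonic polynomial of degree $l$. The Funk–Hecke formula gives $\int hv_z=c_lh(z)+O(|z|^{l+1})$ with $c_l>0$.

Products of two homogeneous harmonic polynomials span all polynomials. Indeed, following Calderón, given $a\in\mathbb R^n$ take $a'\perp a$ with $|a'|=|a|$ and expand
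$$(2a\cdot z)^l=\big((a+ia')\cdot z+(a-ia')\cdot z\big)^l .$$
By induction on the degree, linear combinations of the forms $(\int hu)(\int h'u)$ realize every $N$-jet on the family $v_z$. This gives forms $B_t$ with the required expansion.

By (4), $(H+B_0)(v_z)>0$ for small $z\ne0$. As $z$ tends to a boundary point, $v_z/\|v_z\|_p\to0$ almost everywhere. Precompactness then forces $H(v_z/\|v_z\|_p)\to\infty$, while $B_0$ stays bounded on these functions. So positivity can fail only on a compact subset of $\{0<|z|<1\}$.

Add to every $B_t$ the same large multiple of the squared $L^2$ distance from $u$ to the polynomials of degree at most $N$. This form is elementary. On $v_z$ it is $O(|z|^{2N+2})$, and it is positive for $z\neq0$ because $v_z$ is not a polynomial. ∎

### 4.2 Discretization

For small $\delta>0$, let $E^\delta$ be $E_*$ with $K$ replaced by $\min(K,J)$, restricted to level-$l$ step functions. We choose first $J=J(\delta)$ and then $l=l(\delta)$, both tending to infinity, so that the following hold for step functions.

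- **(D1)** $E^\delta(u)\ge\|u\|_2^2$ and $E^\delta(u)+\delta^2H(u)\ge(1-\delta^2)\|u\|_p^2$.
- **(D2)** $E^\delta(w)+\delta^2H(w)\ge(\gamma_2-\delta)\|w\|_2^2$ if $\int w=0$ and $\int xw=0$.
- **(D3)** Let $F$ be a coordinate $x_a$, or $U_\xi$ with $\xi$ in a fixed small complex ball. There is a step function $F^\delta$ with the same integrals against $1$ and $x$ as $F$, such that
$$\|F^\delta-F\|_\infty+\|F^\delta-F\|_H\le\delta^2,\qquad\Big|E^\delta(F^\delta,w)-\int(L_*F)w\Big|\le\delta^2\|w\|_H .$$
Here $\|w\|_H^2=\|w\|_2^2+H(w,\bar w)$.
- **(D4)** If $u_\delta\to u$ in $L^p$ with $H(u_\delta)$ bounded, then $E_*(u)\le\liminf E^\delta(u_\delta)$.

Property (D4) holds because the truncated forms are $L^2$-continuous and increase to $E_*$.

For fixed $\delta$, (D1) and (D2) hold for all functions once $J$ is large. Otherwise, normalized counterexamples would have bounded $H$. They would subconverge in $L^p$ to a function violating the Sobolev inequality or the spectral bound for $E_*$.

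For (D3), the multipliers of the truncated operators increase to those of $L_*$. So the truncated operators applied to $F$ converge to $L_*F$ in $L^2$, uniformly on our compact family of smooth functions. Fix $J$ accordingly. Then take $F^\delta=\Pi_lF$, corrected by $O(2^{-l})$ multiples of the $\Pi_lx_a$, and let $l$ be large. Note that $\|F-\Pi_lF\|_H\le C2^{(\tau-1)l}$.

On the finite set of level-$l$ cells, put
$$E_{\delta,t}=E^\delta+\delta(H+B_t),\qquad\theta=\Pi_lx,\qquad|t|\le1 .$$
The truncated kernel is bounded below by a positive constant, and $H$ has nonnegative edge weights. So for small $\delta$ this is a finite system with all $c_{ij}>0$ and $\|V-1\|_\infty=O(\delta)$.

By (D1)–(D3), it is $\Lambda$-regular with $\Lambda$ independent of $\delta$ and $t$; the $e_a$ are multiples of the $x_a^\delta$. From now on we use the constants of Lemma 1 for $4\Lambda$, and decrease $r$ when needed.

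**Proposition 3.**

1. As $\delta\to0$, $(q_{\delta,t}-1)/\delta\to b_t$ uniformly for $|t|\le1$ and complex $|\xi|<r$.
2. As $(\delta,t)\to0$, the nonnegative minimizers of $Q_{\delta,t}$ with $\|u\|_p=1$ tend to $1$ in $L^p$.

*Proof.* (1) Take $v=U_\xi^\delta\in S_\xi$. For small $r$ and $\delta$ we have $\|v-1\|_*\le r_0$. By (5) and (D3),
$$Q(v)=1+\delta b_t(\xi)+O(\delta^2),\qquad|DQ(v)w|\le C\delta\|w\|_E+C\delta|H(U_\xi,w)| .$$
If $\|w\|_E\le1$, then $\sqrt\delta\,w$ is bounded for $\|\cdot\|_H$ and tends to $0$ in $L^2$. It therefore tends to $0$ weakly for $\|\cdot\|_H$. The $U_\xi$ lie in a compact set for this norm, so $\delta H(U_\xi,w)=o(\sqrt\delta)$ uniformly. Lemma 1(3) gives $q(\xi)=Q(v)+o(\delta)$.

(2) We have $E_{\delta,t}(u)\le E_{\delta,t}(1)=1$. By (D1),
$$(1-\delta)H(u)+B_t(u)\le\delta .$$
Thus $H(u)$ is bounded and $E^\delta(u)\le1+O(\delta)$. A subsequence converges in $L^p$ to some $u_0\ge0$ with $\|u_0\|_p=1$, $E_*(u_0)\le1$ and $(H+B_0)(u_0)\le0$. So $u_0$ is a multiple of some $v_z$, and Lemma 2 forces $z=0$. ∎

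## 5. From graphs to manifolds

Put $\kappa=c_n(n-2)|S^{n-1}|$, and normalize Green's functions by $L_gG(x,\cdot)=\kappa\delta_x$. In flat coordinates centred at the pole, $G$ is then $|y|^{2-n}$ plus a harmonic function. All families of metrics below are continuous in $C^\infty$.

### 5.1 Almost scalar-flat spheres

We need metrics $h_s$ on $S^n$, for a small real parameter $s$, that are all equal and flat on a ball $U$ with centre $o$. Their first eigenfunctions $\varphi_s>0$ for $L_{h_s}$ should satisfy
$$\varphi_s(o)=1,\qquad\int\varphi_sL_{h_s}\varphi_s=s.\tag{6}$$

Any metric can be made flat on a tiny ball by cutting off in normal coordinates. This changes the metric little in $C^0$ and keeps the curvature bounded, so it preserves a strict sign of the first eigenvalue of $L$. Both signs occur on $S^n$.

Join a positive and a negative metric, equal and flat on $U$, by a line segment. Along it $\int\varphi L\varphi$ is analytic and changes sign, so it has a zero of odd order. Near that zero we use its value as the parameter $s$. By scaling, we can prescribe either the radius of $U$ or the value of $\int\varphi_0^p$.

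### 5.2 Prescribing Green's functions

Let $\Gamma$ be a finite connected graph. Let $c_{ij}(t)$ be continuous in $t$ on a closed ball, positive on the edges of $\Gamma$, and zero on non-edges. Let $M$ admit positive scalar curvature. Put $M'=M$ if $n\ge4$, and $M'=M\#\,b_1(\Gamma)(S^1\times S^2)$ if $n=3$.

**Lemma 4.** For every $\epsilon>0$ there are points $x_i\in M'$, a constant $b>0$, and metrics $\gamma_t$ on $M'$ with $L_{\gamma_t}>0$ such that
$$|b^{-1}G_{\gamma_t}(x_i,x_j)-c_{ij}(t)|<\epsilon\qquad(i\ne j).$$
The metrics are flat and independent of $t$ on disjoint balls of radius $2$ about the $x_i$.

*Proof.* **Step 1: pieces.** For each vertex $i$ take a manifold $X_i$ with $L>0$ and a flat ball. Let $X_1=M$, and let the others be spheres. In the flat ball mark a point $x_i$, and a point $y_{ie}$ for each edge $e$ at $i$.

For each edge $e=ij$ take $X_e=(S^n,h_s)$ with $s>0$, and mark points $y_{ei},y_{ej}\in U$. After scaling, all marked points have disjoint flat balls of radius $2$.

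By (6), as $s\downarrow0$,
$$G_e(y_{ei},y_{ej})=\frac{\kappa\varphi_0(y_{ei})\varphi_0(y_{ej})+o(1)}s .$$
On $X_e$ choose $s=C_e/(b_0c_{ij}(t))$, with a suitable constant $C_e$ and with $b_0$ large. Then
$$b_0^{-1}\,G_i(x_i,y_{ie})\,G_e(y_{ei},y_{ej})\,G_j(y_{je},x_j)\tag{7}$$
is uniformly as close to $c_{ij}(t)$ as we like.

**Step 2: necks.** For each pair $y=y_{ie}$, $y'=y_{ei}$, remove the balls of radius $\rho^2$. Identify the annuli $\rho^2<|z|<1$ by $z'=\rho^2z/|z|^2$, using coordinates that make the gluing compatible with orientations of the flat balls. This gives a conformal structure on
$$M''=M\#\,b_1(\Gamma)(S^1\times S^{n-1}).$$
Choose a metric in it that is cylindrical on the necks, independent of $t$ in the radius-$2$ balls about the glued points, and unchanged elsewhere.

On each piece with infinite cylindrical ends, Hardy's inequality gives $\int uLu\ge c\int u^2$. A quadratic partition of unity with gradients $O(1/|\log\rho|)$ then shows that $L>0$ on $M''$ for small $\rho$.

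Put $\varepsilon=\rho^{n-2}$. To construct $G(x_i,\cdot)$, take as unknowns bounded harmonic functions $a_y$ on the unit balls about the glued points. The Kelvin transform
$$\mathcal Ka_{y'}(z)=\varepsilon|z|^{2-n}a_{y'}(\rho^2z/|z|^2)$$
is harmonic for $|z|>\rho^2$. Let $\chi$ equal $1$ on $|z|\le3/2$ and be supported in $|z|<2$. On each piece, with its original metric, form the sum over its glued points $y$ of
$$\chi\,\mathcal Ka_{y'}-L^{-1}\big([L,\chi]\mathcal Ka_{y'}\big).\tag{8}$$
On $X_i$, add $G_i(x_i,\cdot)$.

These functions patch to the Green's function of $M''$ if, near each $y$, subtracting $\mathcal Ka_{y'}$ leaves $a_y$. This condition is a linear equation $a=a^0+\varepsilon\mathcal Aa$. Here $a^0$ is supported on $X_i$, and $\mathcal A$ is uniformly bounded and moves data across exactly one neck. We solve it by the Neumann series.

Outside the unit ball about $y$, the function (8) equals
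$$\varepsilon\big(a_{y'}(0)\,G(y,\cdot)+O(\rho^2\|a_{y'}\|_\infty)\big).$$
Reaching $X_j$ from $X_i$ takes at least two necks, and exactly two only through $X_{ij}$. Hence $G(x_i,x_j)/(b_0\varepsilon^2)$ tends to (7) if $ij$ is an edge, and to $0$ otherwise, uniformly in $t$. Fix a small $\rho$. This proves the lemma for $n=3$.

**Step 3: removing the handles when $n\ge4$.** Choose a spanning tree of $\Gamma$. For each remaining edge choose a circle in $M''$ that crosses this edge once and returns through the tree. The circles can be taken disjoint, away from the balls about the $x_i$, and inside the region where the metric is independent of $t$. Their normal bundles are trivial. Surgery on them cancels the handles and yields $M$.

After a $t$-independent conformal change near the circles, the scalar curvature is positive on a closed tubular neighbourhood $\mathcal T$ of them. (Use the first eigenfunction for one value of $t$.) The circles have codimension at least $3$. The construction of Gromov and Lawson [GL] therefore performs the surgeries inside arbitrarily thin tubes, with positive scalar curvature on the new part, and independently of $t$.

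Let the tubes shrink, and let $\mathcal C$ be the complement of $\mathcal T$. Suppose $\int uLu$ and $\int_{\mathcal C}u^2$ are bounded above along a sequence. Since $R>0$ off $\mathcal C$, a subsequence converges weakly in $H^1_{\rm loc}$ away from the circles, and strongly in $L^2(\mathcal C)$. The circles have zero capacity, so the limit lies in $H^1(M'')$. Its energy is at most the lower limit of the energies.

Since $L>0$ on $M''$, this shows that $\int uLu\ge c\int_{\mathcal C}u^2$ for thin tubes, uniformly in $t$. In particular $L>0$ after surgery.

Finally, write $G(x_i,\cdot)=\chi|y|^{2-n}-L^{-1}([L,\chi]|y|^{2-n})$. The last term has bounded energy, and every weak limit of it solves the same equation on $M''$. By interior estimates, $G(x_i,x_j)$ converges to its value on $M''$, uniformly in $t$. ∎

### 5.3 Realizing a finite system

**Proposition 5.** Consider a continuous family of $\Lambda$-regular finite systems, with fixed $m_i$ and $\theta$, with $c_{ij}(t)$ as in §5.2, and with $\|V-1\|_\infty\le\eta_1<\eta_0$. Let $\omega$ be the supremum of $\|a-1\|_p$ over all $t$ and all nonnegative minimizers $a$ with $\|a\|_p=1$.

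For every small $\epsilon>0$ there is a continuous family of $4\Lambda$-regular systems on $M'$ with the following properties.

1. Their forms are a fixed positive multiple of $\int uL_{g_t}u$, for unit-volume metrics $g_t$.
2. $\|V-1\|_n\le\eta_1+\epsilon$.
3. Their functions $q_t$ are within $\epsilon$ of those of the finite systems, for complex $|\xi|\le r/2$.
4. Every positive minimizer with $\|u\|_p=1$ satisfies $\|u-1\|_p\le\omega+\epsilon$.

*Proof.* A uniformly small change of the $c_{ij}$ leaves the finite systems $2\Lambda$-regular, changes $q_t$ little, and can increase $\omega$ only a little. By Lemma 4 we may therefore assume that $G_{\gamma_t}(x_i,x_j)=b\,c_{ij}(t)$ exactly. We suppress $t$. In all limits below $t$ may vary along a convergent sequence, which gives uniformity in $t$.

**Step 1: the metric.** Put $G_i=G(x_i,\cdot)$. The metric $\hat\gamma=(\sum G_i)^{p-2}\gamma$ is scalar-flat. In the inverted coordinate $w=y/|y|^2$, its $i$-th end is $\Omega_i^{p-2}dw^2$ on $|w|\ge1$. Here $\Omega_i$ is harmonic and
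$$\Omega_i=1+A_i|w|^{2-n}+O(|w|^{1-n}).$$

For a vector $a$, the $\hat\gamma$-harmonic function with limit $a_i$ on the $i$-th end is $\mathcal H_a=\sum a_jG_j/\sum G_j$. On that end,
$$\mathcal H_a=a_i+b\sum_jc_{ij}(a_j-a_i)|w|^{2-n}+O(|w|^{1-n}).$$
Integration by parts gives
$$c_n\int|\nabla\mathcal H_a|^2=\kappa b\,D(a).\tag{9}$$
This is the least energy among functions $u$ with $u-a_i\in L^p$ on each end.

For each $i$ take a sphere $Z_i$ from §5.1 with $\int\varphi_0^p=m_i$. With a new small $\rho$ and $\varepsilon=\rho^{n-2}$, use on $Z_i$ the parameter
$$s_i=\varepsilon\kappa\,(A_i+b\,m_iV_i).$$
Remove the ball $|z|<\rho$ about $o$ from each $Z_i$. Remove the ends $|w|>1$ from $\hat\gamma$, and call what remains the core. Gluing by $z=\rho w$ gives a manifold diffeomorphic to $M'$.

Define $\bar g$ to be $\rho^2\hat\gamma$ on the core and $\Phi_i^{p-2}h_{s_i}$ on $Z_i$, where
$$\Phi_i=1+\chi_1(z/\rho)(\varphi_{s_i}-1)+\chi(z)\big(\Omega_i(z/\rho)-1\big).$$
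Here $\chi$ is a fixed cutoff supported in $U$ and equal to $1$ near $o$. The factor $\chi_1(z/\rho)$ vanishes for $|z|\le2\rho$ and equals $1$ outside $|z|\le3\rho$. The metric $\bar g$ is smooth, and on $Z_i$ it is uniformly equivalent to $h_0$.

Let $M_i$ be the remaining part of $Z_i$, with the core added to $M_1$. Then $\operatorname{vol}M_i\to m_i$ as $\rho\to0$.

**Step 2: scalar curvature.** It vanishes on the core. Let $R''$ be its part on the annuli $|z|\le3\rho$. There it is $O(1/\rho)$, so
$$\|R''\|_1=O(\rho\varepsilon),\qquad\|R''\|_{n/2}=O(\rho).$$
On the rest of $Z_i$,
$$L\Phi_i=L\varphi_{s_i}+\varepsilon A_i[L,\chi]|z|^{2-n}+O(\rho\varepsilon),$$
so the remaining part $R'$ of the curvature is $O(\varepsilon)$.

Pairing $L(\chi|z|^{2-n})$ with $\varphi_0$ gives $\int\varphi_0[L,\chi]|z|^{2-n}=-\kappa$. Therefore
$$\int_{M_i}R'=s_i-\varepsilon\kappa A_i+o(\varepsilon)=\varepsilon\kappa b\,(m_iV_i+o(1)).\tag{10}$$

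**Step 3: convergence of energies.** Put $E_\rho(u)=(\varepsilon\kappa b)^{-1}\int uL_{\bar g}u$. Let $\bar u_i$ be the mean of $u$ on $M_i$. Then
$$\|u-\bar u_i\|_{L^p(M_i)}\le C\|\nabla u\|_2.\tag{11}$$
On the punctured spheres this follows by extending $u$ across the small ball with a scale-invariant gradient bound. On the core it follows from the scale-invariant Sobolev–Poincaré inequality for the core together with one collar.

Using (11) and the bounds on $R''$, we get
$$E_\rho(u)=\frac{c_n+o(1)}{\varepsilon\kappa b}\int|\nabla u|^2+\frac1{\varepsilon\kappa b}\int R'u^2+o(1)\sum\bar u_i^2.\tag{12}$$

Write $u_\rho\to a$ if $\|u_\rho-a_i\|_{L^p(M_i)}\to0$ for all $i$. Let $E$ be the form of the finite system. We claim the following.

- **(C1)** If $\|u_\rho\|_p$ and $E_\rho(u_\rho)$ are bounded above, a subsequence converges to some $a$. Along it, $E(a)\le\liminf E_\rho(u_\rho)$.
- **(C2)** For every $a$ there are functions $u^a_\rho\to a$ with $E_\rho(u_\rho^a)\to E(a)$.
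- **(C3)** If $u_\rho\to a$ with bounded energy, then $E_\rho(u_\rho,u_\rho^{a'})\to E(a,a')$.

For (C1), formula (12) gives $\|\nabla u_\rho\|_2^2=O(\varepsilon)$, and then (11) gives subconvergence. The metrics $\rho^{-2}\bar g$ converge locally to $\hat\gamma$. In these metrics $\nabla u_\rho$ is bounded in $L^2$, and $u_\rho-\bar u_i$ is bounded in $L^p$ on the $i$-th end. Pass to a weak limit and use (9) and (10).

For (C2), take $\mathcal H_a$ on the core and $a_i+\chi(z)(\mathcal H_a(z/\rho)-a_i)$ on $Z_i$. For (C3), apply (C1) to $u_\rho^{a'}+hu_\rho$ and let $h\to0$ from both sides.

**Step 4: the conformal representative.** By (C1), $E_\rho(u)\ge(4\Lambda)^{-1}\|u\|_p^2$ for small $\rho$. Fix functions $\zeta_i\in C_c^\infty(Z_i\setminus\{o\})$ with $0\le\zeta_i\le2$. With respect to $\varphi_0^p\,d\mathrm{vol}_{h_0}$, require that $\int\zeta_i=m_i$ and that $\|\zeta_i-1\|_n$ be small compared with $\epsilon$.

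Let $F=\sum V_i\zeta_i$, and solve $L_{\bar g}\psi=\varepsilon\kappa bF$. Then $\psi>0$, and $\psi$ has bounded energy. By (C3), any limit $a$ of $\psi$ satisfies
$$E(a,a')=\sum m_iV_ia_i'=E(1,a')\qquad\text{for all }a'.$$
Hence $\psi\to1$ in $L^p$. By interior estimates, the convergence is uniform on $\operatorname{supp}F$.

Set $g=(\psi/\|\psi\|_p)^{p-2}\bar g$. The form $(\varepsilon\kappa b)^{-1}\int uL_gu$ has potential $\|\psi\|_p^{p-2}F\psi^{1-p}\ge0$. This gives properties 1 and 2. By conformal covariance and $\psi\to1$, statements (C1)–(C3) also hold for $g$.

Define the new $\theta$ to be $\sum\theta(i)\zeta_i$ minus its mean. If $u_\rho\to a$, then $\int u_\rho\theta\to\sum m_ia_i\theta(i)$. So (C1) and (C2) give $4\Lambda$-regularity. They also show that minimizers subconverge to minimizers, which is property 4.

**Step 5: reduced functions.** Fix a real $\xi$ with $|\xi|<r$. A subsequence of the critical points $u_\rho(\xi)$ converges to some $a\in S_\xi$ with $\|a-1\|_*\le r_0$. They satisfy
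$$Lu=\lambda(u)u^{p-1}+c_0+c\cdot\theta,$$
with bounded coefficients by (3). By (C3), this equation passes to the limit.

Testing the equation with $u_\rho(\xi)$, and its limit with $a$, shows that the energies converge. So $a$ is the critical point given by Lemma 1 for the finite system, and $q_\rho(\xi)\to q(\xi)$. The functions $q_\rho$ are holomorphic and uniformly bounded, so Montel's theorem gives property 3. ∎

## 6. Proof of Theorem B

### The case $k=n$

Take $\delta_j\to0$. By Proposition 3 there are positive $\epsilon_j\to0$ with
$$|(q_{\delta_j,t}-1)/\delta_j-b_t|\le\epsilon_j\qquad(|\xi|<r,\ |t|\le1).$$
Put $\beta_j=C_1\epsilon_j$, where $C_1$ is a large constant depending only on $r$ and the normed space $\mathcal P$.

Apply Proposition 5, with $\Gamma$ complete, on the ball $|t|\le\beta_j$ and with tolerance $\delta_j\epsilon_j$. We obtain systems on manifolds whose functions $q_{j,t}$ satisfy
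$$|(q_{j,t}-1)/\delta_j-b_t|\le2\epsilon_j\qquad\text{for complex }|\xi|\le r/2.\tag{13}$$

**Matching the jet.** Let $J_j(t)\in\mathcal P$ be the $N$-jet of $(q_{j,t}-q_{j,t}(0))/\delta_j$. It is continuous in $t$. By (13) and Cauchy's estimates, $|J_j(t)-P-t|\le\beta_j$. Brouwer's theorem, applied to $t\mapsto t+P-J_j(t)$, gives $t_j$ with $|t_j|\le\beta_j$ and $J_j(t_j)=P$.

Write $q_j=q_{j,t_j}$. By (4), (13) and Cauchy's estimates, there is $r_1>0$, independent of $j$, such that
$$q_j(\xi)-q_j(0)\ge\delta_j\big(P(\xi)-C|\xi|^{N+1}\big)>0\qquad\text{for real }0<|\xi|<r_1.\tag{14}$$

**Global minimality and uniqueness.** Let $u_j>0$ be any Yamabe minimizer of the $j$-th system, with $\|u_j\|_p=1$. One exists and is smooth by the solution of the Yamabe problem. By Propositions 3(2) and 5(4), $\|u_j-1\|_p\to0$.

We have $Lu_j=\lambda_ju_j^{p-1}$. Integrating this equation and using $\|V-1\|_n\to0$ gives $\lambda_j\to1$. For $h\ge1$, test it with $u_j^{2h-1}$. By (R1) and $V\ge0$,
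$$\|u_j^h\|_p^2\le C_h\int u_j^{p-2}u_j^{2h}\le C_h\|u_j^{p-2}-1\|_{n/2}\,\|u_j^h\|_p^2+C_h\|u_j^h\|_2^2 .$$
For large $j$ the first term on the right can be absorbed. By iteration, $u_j$ is bounded in every $L^h$ with $h<\infty$. By interpolation, $u_j-1$ tends to $0$ in each of these spaces. Lemma 1(1) now gives
$$\|u_j-1\|_*\le C\|\lambda_ju_j^{p-1}-V\|_n\to0 .$$

By Lemma 1(2), $u_j/\int u_j=u(\xi_j)$ with $\xi_j\to0$. Minimality gives $q_j(\xi_j)\le q_j(0)$, so (14) forces $\xi_j=0$.

The minimizers $u_j$ were arbitrary. Hence, for large $j$, $u(0)$ is the only minimizer up to scale. A positive multiple of $q_j$ is a reduced function at it, and $q_j-q_j(0)$ has $N$-jet $\delta_jP$. This proves the theorem for $k=n$.

### The case $n=3$, $k=1$

We replace the model of §4 by one whose graph is a path, so that $M'=M$.

Give $[-1,1]$ the measure $d\sigma=\frac2\pi\sqrt{1-x^2}\,dx$, and set
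$$E_*(u)=\int\Big(\tfrac43(1-x^2)u'^2+u^2\Big)d\sigma,\qquad H(u)=\int u'^2dx .$$
The sharp Sobolev inequality for zonal functions on $S^3$ says that $E_*(u)\ge\|u\|_6^2$. Equality holds exactly for the multiples of $v_z=(1-zx)^{-1/2}$, $|z|<1$. The eigenvalues are $\gamma_l=1+\frac43l(l+2)$, so again $\gamma_1=p-1<\gamma_2$. Sets on which $H(u)+\|u\|_2^2$ is bounded are precompact in $C^0$.

Let $T_l$ be the Chebyshev polynomials of the second kind. Their generating function gives
$$\int T_lv_z^2\,d\sigma=(1+y^2)y^l,\qquad z=\frac{2y}{1+y^2},\quad|y|<1.$$
So linear combinations of the forms $\int T_lu^2d\sigma$ realize every jet. The form with $l=N+2$ vanishes to order $N+2$ at $z=0$ and is positive for $z\neq0$. The proof of Lemma 2 therefore applies, with these forms in place of the elementary ones.

Divide $[-1,1]$ into intervals of length $h$. For a step function $u$, let $\hat u$ interpolate linearly between the midpoints and be constant on the two end half-intervals. In $E_*$ and $H$, evaluate the derivative terms on $\hat u$ and the other terms on $u$. This defines $E^\delta$ and $H$ on step functions.

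We have $\|u-\hat u\|_\infty\le\sqrt{hH(\hat u)}$. For $h=h(\delta)$ small, this gives (D1), (D2) and (D4), as well as the precompactness and lower semicontinuity used in Proposition 3. Property (D3) holds because the interpolants of the cell averages of a smooth function converge to it in $H^1(dx)$.

The resulting systems have $c_{ij}>0$ exactly when $|i-j|=1$. Proposition 3 holds with the same proof. Proposition 5, with $\Gamma$ a path, and the argument for $k=n$ now complete the proof. ∎

## 7. Proofs of the corollaries

**Corollary C.** Let $v$ be an isolated unit-volume minimizer, with a reduced function $q$ in $k\geq1$ variables. After scaling, any $u$ near $v$ in $H^1$ can be written as $u(\xi)+w$ with $\int w\theta_a=0$ for all $a$. The functional $Q_g$ is $C^2$ on $H^1\setminus\{0\}$, and near $v$ its Hessian is coercive on such $w$. Hence
$$Q_g(u)-Y\ge q(\xi)-Y+c\|w\|_{H^1}^2,$$
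with equality when $w=0$. Also $\operatorname{dist}(u(\xi),\mathcal M)$ is comparable to $|\xi|$. So the sharp local exponent is $\ell(q-Y)$.

A class with finitely many unit-volume minimizers is not the round one, so its normalized minimizing sequences are precompact in $H^1$ [ENS, Lemma 4.1]. Its stability exponent is therefore the largest local exponent. By Theorem A, this lies in $\mathcal L_n$. Conversely, apply Theorem B with $N>\ell(f)$. Then $\ell(q-Y)=\ell(f)$.

It remains to compute $\bigcup\mathcal L_n$. Suppose $\ell(f)>2$. Split off the nondegenerate variables by the Morse lemma. The remaining germ is nonnegative, so it vanishes to order at least $4$. If its quartic part is positive definite, then $\ell(f)=4$. Otherwise it vanishes to order at least $5$ along some line. By nonnegativity that order is at least $6$, so $\ell(f)\ge6$.

Now let $\alpha\ge6$ be rational. Write $\alpha/2=l+j/m$ with integers $l\ge3$, $m\ge2$ and $0\le j<m$. Let $F(x_0,\dots,x_m)$ have the components
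$$x_ax_{b+1}-x_{a+1}x_b\quad(0\le a,b<m),\qquad x_m-x_0^2,\qquad x_0^{l-1}x_j .$$
Along the curve $x_a=t^{1+a/m}$, $t\downarrow0$, we have $|F|\sim|x|^{\alpha/2}$.

Suppose that $|F|=o(|x|^{\alpha/2})$ along some sequence $x\to0$. Every limit of $x/|x|$ satisfies $x_m=0$ and $x_a^2=x_{a-1}x_{a+1}$ for $0<a<m$. Hence $|x|\sim|x_0|$. The ratios $y_a=x_a/x_0$ then satisfy
$$y_a=y_1^a+o(|x|),\qquad y_m=x_0+o(|x|).$$
So $|y_j|\sim|x_0|^{j/m}$ and $|x_0^{l-1}x_j|\sim|x|^{\alpha/2}$, a contradiction. Thus $\ell(|F|^2)=\alpha$. ∎

**Corollary D.** Apply Theorem B with $N>2m$ to $f=\xi_1^{2m}+\xi_2^2+\dots+\xi_n^2$, or to $f=\xi^{2m}$ if $n=3$. The minimizer has nullity one, and its stability exponent is $2m$ by the preceding proof.

The one-variable reduced function used in [CCR] is the minimum of $Q$ over nearby unit-volume factors with a given projection to the kernel. Stability bounds it below by $Y+c|\xi|^{2m}$. The curve $u(\xi_1,0,\dots,0)$, normalized to unit volume, bounds it above by $Y+C|\xi|^{2m}$. So its leading term is positive and has degree $2m$, which is the Adams–Simon condition of order $2m$.

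Under that condition, [CCR, Theorem 2] gives a Yamabe flow whose $C^{2,\alpha}$ distance to the minimizer is comparable to $(1+t)^{-1/(2m-2)}$. ∎
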